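\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{algorithmic}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{algorithm}[theorem]{Algorithm}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}[1]{\mathcal #1}
\newcommand{\Inc}{\operatorname{Inc}(\N)}
\newcommand{\Sinf}{\mathfrak S_\infty}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\wt}{wt}
\newcommand{\oinc}{\mathrm{inc}}
\newcommand{\ozero}{\mathrm{zero}}
\newcommand{\omax}{\mathrm{max}}

\begin{document}
\title[Equivariant implicitization]{Equivariant implicitization of symmetric polynomial maps}
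\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Equivariant Gr\"obner bases compute the equations of a symmetric model whose parametrization is monomial. We solve the same problem for arbitrary polynomial parametrizations in characteristic zero. An algorithm is given that finds generators of the full ideal up to symmetry. Their degree and the number of indices they involve are bounded by a computable function of the size of the input, and we prove that no such function is primitive recursive. We also construct a parametrization whose ideal has no finite equivariant Gr\"obner basis for any monomial order, so that direct elimination cannot take the place of the algorithm.
\end{abstract}

\maketitle

\section{Introduction}
Many statistical models attach a few parameters to each of $n$ objects, and express every observable quantity as a polynomial in the parameters of boundedly many objects. As $n$ grows, the relations among the observables form an ideal invariant under the infinite symmetric group $\Sinf$. The implicitization problem is to compute generators of this ideal up to symmetry. When each observable has at most one index, the ambient ring is Noetherian up to symmetry \cite{Coh67,AH07,HS12} and the problem is solved by elimination. With two or more indices the ring is not Noetherian. For monomial parametrizations the ideal is nevertheless finitely generated up to symmetry \cite{DEKL15}. Krone \cite{Kro16} made this effective, by proving that the ideal has a finite equivariant Gr\"obner basis for a suitable order and that elimination finds it.

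Less has been established for polynomial parametrizations. The standard example is the Gaussian $k$-factor model, for which finite generation was asked in \cite{DSS07}. It was proved for $k=2$ by an equivariant Gr\"obner basis computation \cite{BD11}, and up to radical for all $k$ in \cite{Dra10}. In \cite{DEFM22} finite generation up to radical is proved for all polynomial parametrizations, and the statement for the ideal itself is conjectured. There is also an implicitization algorithm for varieties with general linear symmetry \cite{BDV22}, which likewise produces set-theoretic equations. Hillar and Sullivant \cite[Section 5]{HS12} ask for bounds, in terms of the input data, on the point where a chain of kernels stabilizes. Hillar, Krone and Leykin \cite[Section 5]{HKL16} ask about Gr\"obner bases of kernels of general equivariant polynomial maps.

In this paper we address these computational questions. Theorem \ref{thm:alg} gives an algorithm that solves the ideal-theoretic implicitization problem for every polynomial parametrization in characteristic zero, together with a computable stabilization bound that does not depend on the coefficients. In particular it computes the ideal of the $k$-factor model for any $k$. Finite generation is not assumed, but follows from the correctness of the algorithm. Theorem \ref{thm:nogb} shows that the method of \cite{BD11,Kro16} cannot achieve this: there is an explicit parametrization whose kernel has no Gr\"obner basis of bounded degree, whatever the monomial order. Theorem \ref{thm:ack} shows that any stabilization bound grows at an Ackermannian rate. So the bound requested by Hillar and Sullivant exists and can be taken computable, but not primitive recursive.

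The algorithm uses a single equivariant Gr\"obner basis, in an auxiliary ring that is Noetherian up to symmetry, and passes from there to the kernel through invariant theory. The use of reductive groups to transfer finiteness to matrices of bounded rank is due to Draisma \cite{Dra10}, and the observation that polynomial parametrizations give tensors of bounded rank with missing diagonal is basic to \cite{DEFM22}. The missing diagonal is the obstacle to combining the two. We remove it by a rescaling with Vandermonde determinants, in the manner of the displacement equation for Cauchy-like matrices.

\section{Preliminaries}
Let $K$ be a field, $\N=\{1,2,\ldots\}$ and $[n]=\{1,\ldots,n\}$. Write $\Sinf$ for the group of finitary permutations of $\N$ and $\Inc$ for the monoid of strictly increasing maps $\N\to\N$. Both act on variables through their indices.

A polynomial ring $K[X]$ has {\em width one} if $X$ consists of finitely many {\em fixed} variables, which have no index, and finitely many {\em rows} $\{x_{a,i}\mid i\in\N\}$. The variables with index $i$ form the {\em column} $x_i$. If $f$ involves only fixed variables and the first $k$ columns, and $\alpha\in\N^k$, then $f(x_\alpha)$ denotes the result of replacing each $x_j$ by $x_{\alpha_j}$.

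A monomial order {\em respects} $\Inc$ if $u\le v$ implies $\rho u\le\rho v$ for all $\rho\in\Inc$. For such an order, an {\em equivariant Gr\"obner basis} of an invariant ideal is a subset whose $\Inc$-orbits form a Gr\"obner basis.

\begin{theorem}[\cite{Coh67,AH07,HS12,BD11}]\label{thm:known}
In a polynomial ring of width one, every $\Inc$-invariant ideal has a finite equivariant Gr\"obner basis for every order that respects $\Inc$. The equivariant Buchberger algorithm computes one from finitely many generators up to symmetry.
\end{theorem}

A lexicographic order that compares one row at a time, with $x_{a,1}<x_{a,2}<\cdots$, respects $\Inc$. Therefore any collection of rows and fixed variables can be eliminated effectively from an invariant ideal in such a ring.

\begin{definition}
Let $K[X]$ have width one, and let $B=K[X]/\mathfrak a$ where $\mathfrak a$ is generated by the $\Sinf$-orbits of a given finite set, possibly empty. Let
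\[ Y=\{y_{p,\alpha}\mid p\in[s],\ \alpha\in\N^{k_p}\text{ with distinct entries}\}. \]
A {\em symmetric parametrization} is a homomorphism
\[ \phi:K[Y]\to B,\qquad y_{p,\alpha}\mapsto f_p(x_\alpha), \]
where $f_p\in K[X]$ involves only fixed variables and the first $k_p$ columns.
\end{definition}

Variables with symmetries such as $y_{ij}=y_{ji}$ are covered as well, since one can impose these identifications on the kernel afterwards. We write $Y_n$ for the set of variables with all indices in $[n]$, and put $I=\ker\phi$ and $I_n=I\cap K[Y_n]$.

\begin{example}
The Gaussian $k$-factor model is given by $y_{ij}\mapsto\sum_{a=1}^k x_{a,i}x_{a,j}$ for $i\ne j$. The diagonal entries of its covariance matrix contain free parameters and take part in no relations.
\end{example}

\begin{definition}
The {\em size} of a polynomial is the larger of its degree and the number of distinct indices it involves. A symmetric parametrization has {\em complexity at most $c$} if $c$ bounds the numbers of fixed variables, rows and given generators of $\mathfrak a$, the integers $s$ and $k_p$, and the sizes of the $f_p$ and of the given generators of $\mathfrak a$.
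\end{definition}

We use the following classical facts, for which see \cite{Pro07}. Let $K$ have characteristic zero, $V=K^r$ and $G=\GL(V)$.
\begin{enumerate}
\item[(F1)] Taking $G$-invariants is exact on rational representations.
\item[(F2)] The invariants in $V^{\otimes a}\otimes (V^*)^{\otimes b}$ are zero unless $a=b$, and then they are spanned by the complete contractions.
\item[(F3)] The highest weight of any irreducible $\GL_n$-constituent of $(K^n)^{\otimes k}\otimes\Sym(V\otimes K^n)$ is a partition with at most $r+k$ parts. This follows from the Cauchy and Pieri formulas.
\item[(F4)] For finite-dimensional rational representations $U$ and $W$, the $\Sym(W)^G$-module $(U\otimes\Sym W)^G$ is finitely generated, and generators can be computed.
\end{enumerate}
For (F4), compute algebra generators of $\Sym(U\oplus W)^G$ by Derksen's algorithm \cite{Der99} and take their components of degree one in $U$.

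\section{An equivariant implicitization algorithm}\label{sec:alg}
In this section $K$ has characteristic zero. Algorithms are allowed to do arithmetic in $K$ and to test equality in $K$.

\begin{theorem}\label{thm:alg}
Given any symmetric parametrization $\phi$, Algorithm \ref{alg:main} terminates and returns a finite set whose $\Sinf$-orbits generate $\ker\phi$.

Moreover there is a computable function $N:\N\to\N$, independent of $K$, with the following property. If $\phi$ has complexity at most $c$, then $I$ and every $I_n$ are generated by polynomials of size at most $N(c)$.
\end{theorem}

We may assume that every $k_p\ge1$. A variable $y_p$ with no index can be replaced by a row of variables $y_{p,i}$, all with the same image. The substitution $y_{p,i}\mapsto y_p$ carries the new kernel onto the old one and does not increase size.

\subsection{Filling in the diagonal}
Put $k_{s+1}=k_{s+2}=1$ and $k=\max_p k_p$. Define a variable set in which repeated indices are allowed,
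\[ Y'=\{y'_{p,\alpha}\mid p\in[s+2],\ \alpha\in\N^{k_p}\}. \]
Give $y'_{p,\alpha}$ the multidegree $\varepsilon_{\alpha_1}+\cdots+\varepsilon_{\alpha_{k_p}}$, where $\varepsilon_1,\varepsilon_2,\ldots$ are the unit vectors. The {\em weight} $\wt F$ of a multihomogeneous polynomial is the sum of the entries of its multidegree. It is an upper bound for the size of $F$.

Introduce new rows $z_i$ and $t_i$. Write $\Delta(z_\alpha)=\prod_{j<j'}(z_{\alpha_j}-z_{\alpha_{j'}})$ and $t_\alpha=\prod_j t_{\alpha_j}$. Define $\theta:K[Y']\to K[Y][z]$ by $\theta(y'_{s+1,i})=1$, $\theta(y'_{s+2,i})=z_i$, and for $p\le s$,
\[ \theta(y'_{p,\alpha})=\begin{cases}\Delta(z_\alpha)\,y_{p,\alpha}&\text{if $\alpha$ has distinct entries,}\\ 0&\text{otherwise.}\end{cases} \]
Extend $\phi$ by $z_i\mapsto z_i$, and define
\[ \phi':K[Y']\to B[z,t],\qquad y'_{p,\alpha}\mapsto t_\alpha\,\phi(\theta(y'_{p,\alpha})). \]
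The purpose of the construction is that for $p\le s$ the formula
\begin{equation}\label{eq:full}
\phi'(y'_{p,\alpha})=t_\alpha\,\Delta(z_\alpha)\,f_p(x_\alpha)
\end{equation}
holds for {\em every} $\alpha\in\N^{k_p}$, since both sides vanish when $\alpha$ has a repeated entry.

If $F$ has multidegree $d$ then $\phi'(F)=t^d\phi(\theta(F))$. Hence $\ker\phi'$ is multigraded, and a multihomogeneous $F$ lies in $\ker\phi'$ if and only if all coefficients of $\theta(F)$, as a polynomial in $z$, lie in $I$. We call these the {\em coefficient polynomials} of $F$. Their size is at most $\wt F$.

\begin{proposition}\label{prop:theta}
Suppose $\ker\phi'$ is generated in weight at most $D$. Then each $I_n$ is generated by the coefficient polynomials of the multihomogeneous elements of $\ker\phi'\cap K[Y'_n]$ of weight at most $D$.
\end{proposition}
\begin{proof}
Let $I^\circ_n\subseteq I_n$ be the ideal that these polynomials generate. Take $f\in I_n$ of degree $m$, and put $\Delta_n=\prod_{i<j\le n}(z_i-z_j)$. The ring $\theta(K[Y'_n])$ contains $z_1,\ldots,z_n$. It also contains $\Delta_n y_{p,\alpha}$ for each $y_{p,\alpha}\in Y_n$, because $\Delta(z_\alpha)$ divides $\Delta_n$. So $\Delta_n^m f=\theta(F)$ for some $F\in K[Y'_n]$. Multiplying the terms of $F$ by suitable monomials in $y'_{s+1,1},\ldots,y'_{s+1,n}$, we can make $F$ multihomogeneous. Then $F\in\ker\phi'$.

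Write $F$ as a multihomogeneous combination of elements of $\ker\phi'$ of weight at most $D$. Its multidegree is supported on $[n]$, so everything in this expression lies in $K[Y'_n]$. Applying $\theta$ gives $\Delta_n^m f\in I^\circ_n[z]$. Taking the coefficient of any monomial occurring in $\Delta_n^m$ shows that $f\in I_n^\circ$.
\end{proof}

\begin{example}
For $y_{ij}\mapsto x_ix_j$, the images $t_it_j(z_i-z_j)x_ix_j$ of the $y'_{ij}$ are the maximal minors of a matrix with two rows. The Pl\"ucker relation $y'_{12}y'_{34}-y'_{13}y'_{24}+y'_{14}y'_{23}$ therefore lies in $\ker\phi'$. Its coefficient polynomial at $z_1z_3$ is the tetrad $y_{12}y_{34}-y_{14}y_{23}$.
\end{example}

\subsection{Factoring through a ring of invariants}
Expand \eqref{eq:full}, and also $\phi'(y'_{s+1,i})=t_i$ and $\phi'(y'_{s+2,i})=t_iz_i$, into monomials. We get monomials $m_1(i),\ldots,m_r(i)$ in the column $(x_i,z_i,t_i)$, each of degree one in $t_i$, and polynomials $\lambda_{p,a}$ in the fixed variables, such that
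\[ \phi'(y'_{p,\alpha})=\sum_{a\in[r]^{k_p}}\lambda_{p,a}\,m_{a_1}(\alpha_1)\cdots m_{a_{k_p}}(\alpha_{k_p}) \]
for all $p$ and $\alpha$. Let $R$ be the polynomial ring of width one with fixed variables $\gamma_{p,a}$ for $p\in[s+2]$ and $a\in[r]^{k_p}$, and with rows $u_{1,i},\ldots,u_{r,i}$. Let $R_n$ be the subring in which all indices $i$ are at most $n$. Give $\gamma_{p,a}$ multidegree $0$ and $u_{b,i}$ multidegree $\varepsilon_i$. Then $\phi'$ factors as
\[ K[Y']\xrightarrow{\ \mu\ }R\xrightarrow{\ \eta\ }B[z,t], \]
where $\eta(\gamma_{p,a})=\lambda_{p,a}$, $\eta(u_{b,i})=m_b(i)$, and
\[ \mu(y'_{p,\alpha})=\sum_a\gamma_{p,a}\,u_{a_1,\alpha_1}\cdots u_{a_{k_p},\alpha_{k_p}}. \]

Let $V=K^r$ and $G=\GL(V)$. Make $G$ act on the span of each column of $R$ as on $V$, and on the span of the $\gamma_{p,a}$ for fixed $p$ as on $(V^*)^{\otimes k_p}$ with the dual basis. This action commutes with $\Sinf$ and preserves multidegree. A complete contraction of copies of the tensors $\gamma_p$ with columns is a product of elements $\mu(y'_{p,\alpha})$. By (F1) and (F2),
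\begin{equation}\label{eq:fft}
\mu(K[Y'_n])=R_n^G\quad\text{for all }n.
\end{equation}
Here it is essential that $Y'$ contains the variables with repeated indices.

The kernel of $\eta$ need not be $G$-stable, so we replace it by
\[ J=\{h\in R\mid \eta(g\cdot h)=0\text{ for all }g\in G\}. \]

\begin{lemma}\label{lem:J}
The ideal $J$ is multigraded, stable under $G$ and $\Sinf$, and satisfies $\ker\phi'=\mu^{-1}(J^G)$. A finite equivariant Gr\"obner basis of $J$ can be computed.
\end{lemma}
\begin{proof}
The map $\eta$ is $\Sinf$-equivariant and takes multidegree to degree in the $t_i$. This gives the first assertions. An invariant lies in $J$ exactly when it lies in $\ker\eta$, which gives the formula for $\ker\phi'$.

Since $K$ is infinite, $J$ is the kernel of the homomorphism
\[ \tilde\eta:R\to B[z,t]\otimes K[G] \]
that sends $h$ to the regular function $g\mapsto\eta(g\cdot h)$. Present $K[G]$ by matrix entries $g_{bb'}$ and a variable $\delta$, subject to $\delta\det g=1$. The polynomial ring $R[X,z,t,g_{bb'},\delta]$ has width one. In it, consider the ideal generated by $\mathfrak a$, by $\delta\det g-1$, and by $v-\tilde\eta(v)$ for the variables $v$ of $R$. This ideal is given by finitely many orbits, and its intersection with $R$ is $J$. Now apply Theorem \ref{thm:known} with an elimination order.
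\end{proof}

To pass from $J$ to $\ker\phi'$ we need two numbers, both defined by finitely many variables. Let $D_0$ be the largest weight in a multihomogeneous generating set of $\ker\mu\cap K[Y'_{r+k}]$, found by ordinary elimination. For a finite-dimensional representation $U$ of $G$, placed in weight zero, let $b(U)$ be the largest weight in a multihomogeneous generating set of the $R_r^G$-module $(U\otimes R_r)^G$, found by (F4). The maximum of the empty set is taken to be $0$.

The next lemma is a form of Weyl's polarization argument. Its application to syzygies follows Snowden \cite{Sno13}.

\begin{lemma}\label{lem:weyl}
The ideal $\ker\mu$ is generated in weight at most $D_0$, and the $R^G$-module $(U\otimes R)^G$ is generated in weight at most $b(U)$.
\end{lemma}
\begin{proof}
It suffices to treat each truncation with $n\ge r+k$. The span of $Y'_n$ is the $\GL_n$-representation $T=\bigoplus_p(K^n)^{\otimes k_p}$, and $R_n=K[\gamma]\otimes\Sym(V\otimes K^n)$. The map $\mu$ is $\GL_n$-equivariant, and the multigrading is the one given by the diagonal torus.

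By \eqref{eq:fft}, the space of minimal generators of $\ker\mu\cap K[Y'_n]$ is $\Tor_1^{K[Y'_n]}(R_n^G,K)$. The Koszul complex exhibits it as a $\GL_n$-subquotient of $T\otimes R_n$. If it is non-zero in weight $e$, then by (F3) it contains a highest weight vector whose multidegree has sum $e$ and is supported on $[r+k]$. In such a multidegree the space of minimal generators is the same as for $n=r+k$. Hence $e\le D_0$.

In the same way, the space of minimal generators of $(U\otimes R_n)^G$ is a $\GL_n$-subquotient of $U\otimes R_n$. Its highest weight vectors have multidegrees supported on $[r]$, so they already occur for $n=r$.
\end{proof}

For multihomogeneous $h\in J$, let $U_h$ be the span of the $G$-orbit of $h$. It is a finite-dimensional representation contained in $J$, and it is computed by linear algebra from the coefficients of the regular map $g\mapsto g\cdot h$.

\begin{proposition}\label{prop:bound}
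Let $H$ be a finite set of multihomogeneous polynomials whose $\Sinf$-orbits generate $J$. Then $\ker\phi'$ is generated in weight at most
\begin{equation}\label{eq:D}
D=\max\bigl(\{D_0\}\cup\{\wt h+b(U_h)\mid h\in H\}\bigr).
\end{equation}
\end{proposition}
\begin{proof}
Multiplication gives a $G$-equivariant surjection
\[ \bigoplus_{h\in H,\ \sigma\in\Sinf}\sigma U_h\otimes R\longrightarrow J, \]
and $\sigma U_h\cong U_h$ as representations. By (F1) this map is surjective on invariants. Lemma \ref{lem:weyl} now shows that $J^G$ is generated as an ideal of $R^G$ in weight at most $D$. By \eqref{eq:fft} its generators lift to $K[Y']$ with the same weights. By Lemma \ref{lem:J} these lifts and $\ker\mu$ together generate $\ker\phi'$, and $\ker\mu$ is generated in weight at most $D_0$.
\end{proof}

\subsection{Description of the algorithm}

\begin{algorithm}\label{alg:main}
$\C F=\operatorname{Implicitize}(\phi)$
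\begin{algorithmic}[1]
\REQUIRE $\phi$ is a symmetric parametrization in characteristic zero.
\ENSURE $\C F$ is a finite set whose $\Sinf$-orbits generate $\ker\phi$.
\smallskip\hrule\smallskip
\STATE form the maps $\theta$, $\mu$ and $\eta$
\STATE $\C G\gets$ an equivariant Gr\"obner basis of $J$
\STATE $H\gets$ the multihomogeneous components of the elements of $\C G$
\STATE $D\gets$ the number \eqref{eq:D}
\STATE $\C F\gets\emptyset$
\FOR{each multidegree $d$ supported on $[D]$ with sum at most $D$}
  \STATE find a basis of $\{F\in K[Y']_d\mid \mu(F)\text{ has normal form }0\text{ modulo }\C G\}$
  \STATE add the coefficient polynomials of its elements to $\C F$
\ENDFOR
\smallskip\hrule\smallskip
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem \ref{thm:alg}]
Step 2 terminates by Lemma \ref{lem:J}. Step 4 takes place in finitely many variables, and the loop is linear algebra in finitely many finite-dimensional spaces. Every multidegree with sum at most $D$ can be moved by $\Sinf$ to one supported on $[D]$. The output is therefore correct by Propositions \ref{prop:bound} and \ref{prop:theta}. These also show that every $I_n$, and hence $I$, is generated in size at most $D$.

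It remains to bound $D$ computably in terms of $c$. The inputs of complexity at most $c$ fall into finitely many families, each parametrized by a finite vector $\xi$ of coefficients. The algorithm consists of Gr\"obner basis computations and linear algebra, so it accesses $\xi$ only through field operations and tests for zero. Fix its choices deterministically, and run it on a vector $\xi$ of indeterminates over $\Q$, following both outcomes of every test. Along each branch, the computed scalars are rational functions of $\xi$ whose denominators have been declared non-zero. Discard a branch as soon as its accumulated equations and inequations have no solution over $\overline{\Q}$, which is decidable.

If this tree had an infinite branch, the compactness theorem would give a field of characteristic zero and a vector $\xi$ over it satisfying all the conditions on that branch. The algorithm would not terminate on that input, a contradiction. By K\"onig's lemma the tree is finite, so it can be computed. Every run over a field of characteristic zero follows one of its branches. We can take $N(c)$ to be the largest value of $D$ at a leaf, over all the families.
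\end{proof}

\section{A kernel with no finite equivariant Gr\"obner basis}\label{sec:nogb}
The Gr\"obner basis used in Algorithm \ref{alg:main} belongs to $J$. We now show that the kernel itself need not have one.

Let $K$ have characteristic different from $2$. Let each column of $X$ consist of three vectors $p_i$, $q_i$ and $v_i=(v_{1,i},v_{2,i})$ of length two, and two more variables $s_i,t_i$. Define $\phi:K[Y]\to K[X]$ by
\begin{align*}
y_{ij}&\mapsto (p_i\cdot q_j)(v_i\cdot v_j), & \tilde y_{ij}&\mapsto (p_i\cdot q_j)\det(v_i,v_j),\\
a_i&\mapsto s_i v_{1,i}, & \tilde a_i&\mapsto s_i v_{2,i},\\
b_i&\mapsto t_i(v_{1,i}+v_{2,i}), & \tilde b_i&\mapsto t_i(v_{1,i}-v_{2,i}),
\end{align*}
where $i\ne j$ and the dot is the standard bilinear form. The source and target rings are of the kind considered in \cite{DEKL15,Kro16}. Only the hypothesis that $\phi$ is monomial has been dropped.

\begin{theorem}\label{thm:nogb}
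Fix any $D$. If $n$ is large enough, then for every monomial order on $K[Y_n]$ the initial ideal of $I_n$ has a minimal generator of degree greater than $D$. The same holds for $I$ and every monomial order on $K[Y]$. In particular $I$ has no finite equivariant Gr\"obner basis for any order.
\end{theorem}

It follows that the ideal of the graph of $\phi$ has no finite equivariant Gr\"obner basis for any order that eliminates $X$. So the elimination procedure of \cite{Kro16} never terminates on this map.

The large generators will come from long paths, as they do for binomial edge ideals \cite{HHHKR10}. Since the order is arbitrary, we first find a set of indices on which it behaves uniformly.

\begin{lemma}\label{lem:ramsey}
For each $m$ there is an $n$ such that for every monomial order on $K[Y_n]$ there are distinct indices $i_1,\ldots,i_m,j_1,\ldots,j_m$ with the following properties.
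\begin{enumerate}
\item Either $y_{i_kj_l}>\tilde y_{i_kj_l}$ for all $k,l$, or $\tilde y_{i_kj_l}>y_{i_kj_l}$ for all $k,l$.
\item If $y^*_{kl}$ denotes the larger of these two variables, then $y^*_{kl}y^*_{k'l'}<y^*_{kl'}y^*_{k'l}$ whenever $k<k'$ and $l<l'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Split $[n]$ into two halves. We use the product Ramsey theorem \cite[Section 5.1]{GRS90}: if the pairs consisting of an $e$-subset of each half are given two colors, then there are subsets of the halves, of any prescribed size when $n$ is large, on which the coloring is constant. Apply this with $e=1$ to obtain (1). Apply it again with $e=2$, coloring each $2\times2$ submatrix of $y^*$ according to whether its diagonal or antidiagonal product is smaller. Listing the $j_l$ in increasing or decreasing order, according to the color, gives (2).
\end{proof}

Fix an order and such indices. Let $P$ be the path $i_1,j_1,i_2,j_2,\ldots,i_m,j_m$. Let $a^*$ be the larger of $a_{i_1},\tilde a_{i_1}$, and $b^*$ the larger of $b_{j_m},\tilde b_{j_m}$. Put
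\[ u=a^*b^*\prod_{k=1}^m y^*_{kk}\prod_{k=1}^{m-1}y^*_{k+1,k}. \]
It has one factor $y^*_e$ for each of the $2m-1$ edges $e$ of $P$.

Adjoin a symbol $\iota$ with $\iota^2=-1$, so that $K[\iota]$ is free over $K$ on $1,\iota$. Identify $v_i$ with $v_{1,i}+\iota v_{2,i}$, and let a bar denote the conjugation $\iota\mapsto-\iota$. Then
\begin{equation}\label{eq:complex}
\begin{gathered}
\phi(y_{ij}+\iota\tilde y_{ij})=(p_i\cdot q_j)\,\bar v_iv_j,\\
\phi(a_i+\iota\tilde a_i)=s_iv_i,\qquad \phi(b_i+\iota\tilde b_i)=(1+\iota)\,t_i\bar v_i.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:lead}
The monomial $u$ is the leading monomial of an element of $I$ whose indices all lie on $P$.
\end{lemma}
\begin{proof}
Define $\Pi_0,\Pi_1\in K[Y]$ by
\begin{multline*}
\Pi_0+\iota\Pi_1=(a_{i_1}+\iota\tilde a_{i_1})(b_{j_m}+\iota\tilde b_{j_m})\\
\times\prod_{k=1}^m(y_{i_kj_k}+\iota\tilde y_{i_kj_k})\prod_{k=1}^{m-1}(y_{i_{k+1}j_k}-\iota\tilde y_{i_{k+1}j_k}).
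\end{multline*}
By \eqref{eq:complex}, each vertex $i$ of $P$ contributes $v_i\bar v_i\in K[X]$ to the image of this product. So the image lies in $(1+\iota)K[X]$, and $\Pi_0-\Pi_1\in I$. Choosing one variable from each factor gives pairwise distinct monomials, and the coefficient of each in the product is a power of $\iota$. Each of them therefore has coefficient $\pm1$ in $\Pi_0-\Pi_1$. The largest is $u$.
\end{proof}

\begin{lemma}\label{lem:standard}
For each edge $e$ of $P$, the monomial $u'=u/y^*_e$ is not the leading monomial of any element of $I$.
\end{lemma}
\begin{proof}
Grade $K[Y]$ by the degrees of the images in each $p_i$, $q_i$, $s_i$ and $t_i$. The ideal $I$ is homogeneous for this grading. Let $\C M$ be the set of monomials with the same degree as $u'$. A monomial in $\C M$ is a product of one of $a_{i_1},\tilde a_{i_1}$, one of $b_{j_m},\tilde b_{j_m}$, and variables $y_{i_kj_l}$ or $\tilde y_{i_kj_l}$, with the same number of edges at each vertex as in $u'$. It suffices to find a point of the model at which $u'$ is non-zero and all smaller monomials of $\C M$ vanish.

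Deleting $e$ splits $P$ into a path $P_1$ containing $i_1$ and a path $P_2$ containing $j_m$. Set all $s_i=t_i=1$. Set $p_i=q_i=(1,0)$ on $P_1$ and $p_i=q_i=(0,1)$ on $P_2$. Then $p_i\cdot q_j$ is $1$ within each piece and $0$ between the pieces. Put $\omega=1$ if the $y^*_{kl}$ are of type $y$, and $\omega=\iota$ otherwise. Put $\xi=1$ if $a^*=a_{i_1}$, and $\xi=\iota$ otherwise. Put $\zeta=1+\iota$ if $b^*=b_{j_m}$, and $\zeta=1-\iota$ otherwise. Finally set
\[ v_{i_k}=\xi,\quad v_{j_l}=\omega\xi\quad\text{on }P_1,\qquad v_{i_k}=\bar\omega\zeta,\quad v_{j_l}=\zeta\quad\text{on }P_2. \]
Then $\bar v_{i_k}v_{j_l}$ equals $\omega$ within $P_1$ and $2\omega$ within $P_2$. By \eqref{eq:complex}, at this point $a^*=1$, $b^*=2$, and $y^*_{kl}\in\{1,2\}$ when $i_k$ and $j_l$ lie in the same piece. So $u'$ is non-zero. The smaller variable vanishes in each of the pairs $\{a_{i_1},\tilde a_{i_1}\}$, $\{b_{j_m},\tilde b_{j_m}\}$ and $\{y_{i_kj_l},\tilde y_{i_kj_l}\}$. Thus a non-vanishing monomial of $\C M$ is $a^*b^*$ times a monomial in the $y^*_{kl}$.

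By Lemma \ref{lem:ramsey}(2), the least monomial of this form in $\C M$ has no factor $y^*_{kl'}y^*_{k'l}$ with $k<k'$ and $l<l'$. Its factors $y^*_{kl}$ can then be listed with both $k$ and $l$ weakly increasing. The degree determines the two multisets of indices, so there is only one such monomial, and $u'$ is of this kind. Hence $u'$ is the least non-vanishing monomial of $\C M$.
\end{proof}

By Lemma \ref{lem:lead}, some minimal generator of the initial ideal divides $u$. By Lemma \ref{lem:standard} it is divisible by all $2m-1$ variables $y^*_e$. This applies to $I$, and to $I_n$ once $n$ is large enough for Lemma \ref{lem:ramsey}. Taking $2m-1>D$ proves Theorem \ref{thm:nogb}.

The theorem concerns the given coordinates $Y$. We do not know whether every symmetric parametrization acquires a finite equivariant Gr\"obner basis after finitely many orbits of redundant coordinates are added.

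\section{A lower bound for stabilization}\label{sec:ack}
Define the Ackermann functions by $A_0(n)=n+1$ and $A_{k+1}(n)=A_k^{n+1}(1)$, where the exponent denotes iteration. The function $k\mapsto A_k(k)$ eventually exceeds every primitive recursive function. In this section $K$ is any field.

\begin{theorem}\label{thm:ack}
For each $k\ge1$ there is a symmetric parametrization of complexity $2^{O(k)}$, with $\mathfrak a=0$ and all $k_p\le1$, such that every generating set of its kernel contains a polynomial of degree at least $A_k(k)$ that involves at least $A_k(k)$ indices. Consequently the function $N$ of Theorem \ref{thm:alg} cannot be chosen primitive recursive.
\end{theorem}

We build large counters out of binomial relations, as Mayr and Meyer do in finitely many variables \cite{MM82}, and pass from these to syzygies, as in \cite{BS88}. The device of labeling a column by two exponents with a fixed sum comes from the Ackermann lower bound of Lazi\'c and Totzke for Petri nets with unordered data \cite{LT17}. Our rules can be applied in both directions, so the simulation has to be exact in both.

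\subsection{Counters and amplifiers}
A {\em net} consists of a polynomial ring of width one, a set of fixed variables called {\em states}, and finitely many rules. The other variables are {\em tokens}. A {\em configuration} is a monomial of degree one in the states. A {\em rule} $u\leftrightarrow v$ is a pair of configurations of one of two kinds. In a {\em global} rule only fixed variables occur. In a {\em local} rule both sides involve column $i$ and no other column, and the rule is available for every $i\in\N$.

Two monomials are {\em equivalent}, written $\sim$, if one is obtained from the other by repeatedly replacing a divisor that is one side of a rule by the other side. Equivalent monomials involve the same columns and have the same degree in the states.

A set of {\em ports} consists of six states $s_o,f_o$ with $o\in\{\oinc,\ozero,\omax\}$. For $C\ge1$ the {\em standard counter} $\C Z_C$ has these six states, fixed tokens $e_0,\ldots,e_C$, and the rules
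\begin{gather*}
s_{\oinc}e_j\leftrightarrow f_{\oinc}e_{j+1}\qquad(0\le j<C),\\
s_{\ozero}e_0\leftrightarrow f_{\ozero}e_0,\qquad s_{\omax}e_C\leftrightarrow f_{\omax}e_C.
\end{gather*}

\begin{definition}
A net with a set of ports is a {\em $C$-counter} if there are distinct monomials $E_0,\ldots,E_C$ in its tokens, called {\em stores}, with the following property. For each port $p$ and each $j$, the configurations equivalent to $pE_j$ whose state is a port are exactly the $p'E_{j'}$ for which $pe_j\sim p'e_{j'}$ in $\C Z_C$.
\end{definition}

To {\em attach} a counter to a net $\C P$ with ports, take the union of the two nets, identifying corresponding ports and no other variables.

\begin{lemma}\label{lem:subst}
Let $u$ be a configuration of $\C P$. With a $C$-counter attached, the configurations equivalent to $uE_j$ whose state belongs to $\C P$ are exactly the $u'E_{j'}$ for which $ue_j\sim u'e_{j'}$ with $\C Z_C$ attached.
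\end{lemma}
\begin{proof}
Cut a sequence of moves at the configurations whose state belongs to $\C P$. Each piece is either one rule of $\C P$, which does not touch the store, or a sequence of rules of the counter leading from a port to a port, which does not touch the tokens of $\C P$. By definition, pieces of the second kind correspond exactly to equivalences in $\C Z_C$.
\end{proof}

A {\em call} $u\xrightarrow{o}v$ abbreviates the two global rules $u\leftrightarrow r s_o$ and $r f_o\leftrightarrow v$, where $r$ is a new fixed token used only for this call. Suppose $\C Z_C$ is attached, the ports are used only by calls, and we start outside the ports with none of the tokens $r$. Then exactly one such token is present whenever the state is a port. So the call has the effect of the rules $ue_j\leftrightarrow ve_{j+1}$ if $o=\oinc$, of $ue_0\leftrightarrow ve_0$ if $o=\ozero$, and of $ue_C\leftrightarrow ve_C$ if $o=\omax$.

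\begin{definition}
Let $F:\N\to\N$. An {\em $F$-amplifier} is a net with disjoint sets of input and output ports such that, for every $C\ge1$, attaching $\C Z_C$ to the input ports gives an $F(C)$-counter on the output ports, with stores of degree one in $e_0,\ldots,e_C$.
\end{definition}

By Lemma \ref{lem:subst}, attaching any $C$-counter to an $F$-amplifier gives an $F(C)$-counter. The stores may depend on $C$ and may be very large. Only the rules have to be small. The {\em length} of a net is the sum of the degrees of the sides of its rules.

\begin{example}\label{ex:base}
Take fixed tokens $\alpha,\beta$ and output ports $s^+_o,f^+_o$, with the following calls to the input ports and one further rule:
\begin{align*}
s^+_{\oinc}\alpha&\xrightarrow{\oinc}f^+_{\oinc}\alpha, & s^+_{\oinc}\alpha&\xrightarrow{\omax}f^+_{\oinc}\beta,\\
s^+_{\ozero}\alpha&\xrightarrow{\ozero}f^+_{\ozero}\alpha, & s^+_{\omax}\beta&\leftrightarrow f^+_{\omax}\beta.
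\end{align*}
This is an $A_0$-amplifier, with stores $\alpha e_0,\ldots,\alpha e_C,\beta e_C$.
\end{example}

\begin{proposition}\label{prop:lift}
From an $F$-amplifier $\C P$ one can construct an amplifier $\C P^+$ for the function $C\mapsto F^{C+1}(1)$, whose length is at most an absolute constant times the length of $\C P$.
\end{proposition}
\begin{proof}
We first describe a chain of $C+1$ copies of $\C P$, and then simulate it by a net that does not depend on $C$.

{\em Step 1: the chain.} Write $p^-$ and $p^+$ for corresponding input and output ports of $\C P$. Form $\C P'$ by attaching a copy of $\C Z_1$ to the input ports, and adding a fixed token $\tau$, six states $p^{\rm out}$, and the rules $p^+\tau\leftrightarrow p^{\rm out}\tau$. Take disjoint copies of $\C P'$, called {\em levels} $0,\ldots,C$. For $1\le j\le C$ add a rule exchanging each $p^-$ of level $j$ with $p^+$ of level $j-1$. This has the effect of identifying these two states.

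We put a token of $\C Z_1$ in level $0$ only, and the token $\tau$ in level $C$ only. In the other levels the rules that need these tokens never apply. By induction and Lemma \ref{lem:subst}, levels $0,\ldots,j$ form an $F^{j+1}(1)$-counter on the ports $p^+$ of level $j$. So the chain is an $F^{C+1}(1)$-counter on the ports $p^{\rm out}$ of level $C$. The states $p^{\rm out}$ of the other levels are never reached.

{\em Step 2: making all rules local.} Write a local rule of $\C P'$ as $qwm_i\leftrightarrow q'w'm'_i$, where $q,q'$ are states, $w,w'$ are monomials in fixed tokens, and $m_i,m'_i$ are monomials in column $i$. Replace it by
\[ qw\leftrightarrow \hat q,\qquad \hat q m_i\leftrightarrow \hat q'm'_i,\qquad \hat q'\leftrightarrow q'w' \]
with new states $\hat q,\hat q'$. These are only new names for $qw$ and $q'w'$, so equivalence of the old configurations is unchanged. Next turn every fixed token into a row, and keep all these tokens in one extra column, which is marked by a new token $h_i$. A global rule $qw\leftrightarrow q'w'$ becomes $qh_iw_i\leftrightarrow q'h_iw'_i$. Each level has one such column, and none of the old local rules applies in it.

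We may therefore assume that the only fixed variables of $\C P'$ are its states, and that each rule has the form $qm_i\leftrightarrow q'm'_i$. A configuration of the chain now consists of a current level $j$, a state $q$ of $\C P'$, and a token monomial $M_l$ for each level $l$. The stores of the chain are linked to one another by increments, so each $M_l$ involves the same finite set of columns in all configurations that can be reached from them. After relabeling, these sets are disjoint for different $l$.

{\em Step 3: the simulation.} The net $\C P^+$ has the variables of $\C P'$, new input ports, fixed tokens $\rho,\bar\rho,b,\bar b$, rows $a_i,\bar a_i,\nu_i,\mu_i$, and the auxiliary states and call tokens introduced below. Its output ports are the $p^{\rm out}$. With $\C Z_C$ attached, a configuration of the chain is encoded as
\begin{equation}\label{eq:code}
q\,e_0\,\rho^j\bar\rho^{\,C-j}\prod_{l=0}^C\Bigl(M_l\prod_{i\text{ in level }l}\nu_i\,a_i^l\,\bar a_i^{\,C-l}\Bigr).
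\end{equation}
The rules linking the levels are simulated exactly by the six global rules $p^-\rho\leftrightarrow p^+\bar\rho$.

The other rules must be restricted to columns of the current level. A {\em test} between states $A$ and $B$ uses four new states $L,L',Q,Q'$, the calls
\[ A\xrightarrow{\ozero}L,\qquad L\xrightarrow{\omax}Q,\qquad Q\xrightarrow{\ozero}B, \]
and for each $W\in\{L,Q\}$ the call and rules
\[ W\xrightarrow{\oinc}W',\qquad W'\mu_i\,\rho\,a_i\leftrightarrow W\mu_i\,b,\qquad W'\mu_i\,\bar\rho\,\bar a_i\leftrightarrow W\mu_i\,\bar b. \]
Suppose the test is entered at $A$ or $B$ with tokens as in \eqref{eq:code}, except that one $\nu_i$, in a column of level $l$, has been replaced by $\mu_i$. Whenever the state is $L$ or $Q$, the value of the attached counter equals the degree in $b$ and $\bar b$. At $L'$ or $Q'$ it is one more. Each $b$ stands for one removed factor $\rho a_i$, and each $\bar b$ for one removed factor $\bar\rho\bar a_i$. The test can be left only with counter value $0$, and then all tokens are as they were on entry. Passing between $L$ and $Q$ requires counter value $C$. The degrees in $b$ and $\bar b$ that can be reached are those from $0$ to
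\[ \min(j,l)+\min(C-j,C-l)=C-|j-l|. \]
So the test connects $A$ and $B$ if and only if $l=j$, and it has no other effect.

For each rule $qm_i\leftrightarrow q'm'_i$ of $\C P'$, give $\C P^+$ new states $q_1,\ldots,q_4$, the rules
\[ q\nu_i\leftrightarrow q_1\mu_i,\qquad q_2\mu_im_i\leftrightarrow q_3\mu_im'_i,\qquad q_4\mu_i\leftrightarrow q'\nu_i, \]
a test between $q_1$ and $q_2$, and another between $q_3$ and $q_4$. The original rule is not included. Consider a sequence of these moves that starts at \eqref{eq:code} and stops on its first return to a state of $\C P'$. One column $i$ is marked throughout. The sequence either changes nothing, or passes both tests and applies the original rule once, in one of its two directions, in column $i$. The second outcome is possible exactly when $i$ belongs to the current level and the original rule applies there.

Thus the configurations equivalent to \eqref{eq:code} whose state belongs to $\C P'$ are exactly the encodings of the equivalent configurations of the chain. By Step 1, $\C P^+$ is the required amplifier. Each step multiplies the length by at most a constant.
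\end{proof}

\subsection{From counters to kernels}
Put $M=A_k(k)$. Example \ref{ex:base} and Proposition \ref{prop:lift} give an $A_k$-amplifier of length $2^{O(k)}$. Attaching $\C Z_k$ gives an $M$-counter, with stores $E_0,\ldots,E_M$. Attach this counter to the net with new states $S,T,L,L'$, new rows $w_i,\bar w_i$, and
\[ S\xrightarrow{\ozero}L,\qquad L\xrightarrow{\oinc}L',\qquad L'w_i\leftrightarrow L\bar w_i,\qquad L\xrightarrow{\omax}T. \]
Let $K[X]$ be the ring of the resulting net, and put $E=E_0w_1\cdots w_M$.

\begin{lemma}\label{lem:run}
The configuration $SE$ is equivalent to a multiple of $T$, and to no other configuration with state $S$. If $E'$ divides $E$ and $SE'$ is equivalent to a multiple of $T$, then $w_1\cdots w_M$ divides $E'$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:subst} we can use the standard counter to analyze configurations $SE_0w$, where $w$ is a monomial in the $w_i$. In every equivalent configuration with state $S$, $L$ or $T$, the counter value equals the degree in the $\bar w_i$. This value is $0$ at $S$ and $M$ at $T$. So the only equivalent configuration with state $S$ is $SE_0w$, and $T$ can be reached if and only if $\deg w\ge M$. This gives the first sentence. If $E'$ lacked some $w_i$ with $i\le M$, its multiple $E/w_i$ would also allow $T$ to be reached, which is impossible.
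\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ack}]
Let $\mathfrak b\subseteq K[X]$ be generated by $T$ and the binomials $u-v$ of all rules. Let $\C B$ be this set of generators together with $S$. It consists of $2^{O(k)}$ orbits of polynomials, each involving at most one column. Put $Y=X\cup\{y_g\mid g\in\C B\}$, take a new fixed variable $t$, and define
\[ \phi:K[Y]\to K[X][t],\qquad x\mapsto x\ \ (x\in X),\qquad y_g\mapsto tg. \]
This is a symmetric parametrization of complexity $2^{O(k)}$ with all $k_p\le1$.

The kernel is graded by the degree in the $y_g$. Its part of degree zero is zero, and its part of degree one is the module of syzygies of $\C B$. Let $\C F$ be any generating set of the kernel. The linear parts of the elements of $\C F$ generate this module, so their coefficients of $y_S$ generate the ideal $(\mathfrak b:S)$. By Lemma \ref{lem:run} this ideal contains $E$. Hence one of these coefficients, say $f$, has a monomial $E'$ that divides $E$.

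We claim that $SE'$ is equivalent to a multiple of $T$. If not, the linear functional that sums the coefficients over the equivalence class of $SE'$ vanishes on $\mathfrak b$, and in particular on $Sf$. Then $f$ has a monomial $E''\ne E'$ with $SE''\sim SE'$. Multiplying by $E/E'$ gives a second configuration with state $S$ equivalent to $SE$, contrary to Lemma \ref{lem:run}. This proves the claim.

By Lemma \ref{lem:run} again, $w_1\cdots w_M$ divides $E'$. So some element of $\C F$ has a term divisible by $w_1\cdots w_M$, as required. Finally, a function $N$ as in Theorem \ref{thm:alg} satisfies $N(2^{Ck})\ge A_k(k)$ for some constant $C$ and all $k\ge1$, so it is not primitive recursive.
\end{proof}

We have not determined the exact growth of the optimal function $N$ between the bounds of Theorems \ref{thm:alg} and \ref{thm:ack}.

\begin{thebibliography}{HHHKR10}

\bibitem[AH07]{AH07}
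M.~Aschenbrenner and C.~J. Hillar.
\newblock Finite generation of symmetric ideals.
\newblock {\em Trans. Amer. Math. Soc.}, 359(11):5171--5192, 2007.

\bibitem[BD11]{BD11}
A.~E. Brouwer and J.~Draisma.
\newblock Equivariant {G}r\"obner bases and the {G}aussian two-factor model.
\newblock {\em Math. Comp.}, 80:1123--1133, 2011.

\bibitem[BDV22]{BDV22}
A.~Blatter, J.~Draisma, and E.~Ventura.
\newblock Implicitisation and parameterisation in polynomial functors.
\newblock arXiv:2206.01555, 2022.

\bibitem[BS88]{BS88}
D.~Bayer and M.~Stillman.
\newblock On the complexity of computing syzygies.
\newblock {\em J. Symbolic Comput.}, 6:135--147, 1988.

\bibitem[Coh67]{Coh67}
D.~E. Cohen.
\newblock On the laws of a metabelian variety.
\newblock {\em J. Algebra}, 5:267--273, 1967.

\bibitem[DEFM22]{DEFM22}
J.~Draisma, R.~H. Eggermont, A.~Farooq, and L.~Meier.
\newblock Image closure of symmetric wide-matrix varieties.
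\newblock arXiv:2212.12458, 2022.

\bibitem[DEKL15]{DEKL15}
J.~Draisma, R.~H. Eggermont, R.~Krone, and A.~Leykin.
\newblock Noetherianity for infinite-dimensional toric varieties.
\newblock {\em Algebra \& Number Theory}, 9(8):1857--1880, 2015.

\bibitem[Der99]{Der99}
H.~Derksen.
\newblock Computation of invariants for reductive groups.
\newblock {\em Adv. Math.}, 141:366--384, 1999.

\bibitem[Dra10]{Dra10}
J.~Draisma.
\newblock Finiteness for the $k$-factor model and chirality varieties.
\newblock {\em Adv. Math.}, 223:243--256, 2010.

\bibitem[DSS07]{DSS07}
M.~Drton, B.~Sturmfels, and S.~Sullivant.
\newblock Algebraic factor analysis: tetrads, pentads and beyond.
\newblock {\em Probab. Theory Related Fields}, 138:463--493, 2007.

\bibitem[GRS90]{GRS90}
R.~L. Graham, B.~L. Rothschild, and J.~H. Spencer.
\newblock {\em Ramsey Theory}.
\newblock Wiley, second edition, 1990.

\bibitem[HHHKR10]{HHHKR10}
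J.~Herzog, T.~Hibi, F.~Hreinsd\'ottir, T.~Kahle, and J.~Rauh.
\newblock Binomial edge ideals and conditional independence statements.
\newblock {\em Adv. in Appl. Math.}, 45:317--333, 2010.

\bibitem[HKL16]{HKL16}
C.~J. Hillar, R.~Krone, and A.~Leykin.
\newblock Equivariant {G}r\"obner bases.
\newblock arXiv:1610.02075, 2016.

\bibitem[HS12]{HS12}
C.~J. Hillar and S.~Sullivant.
\newblock Finite {G}r\"obner bases in infinite dimensional polynomial rings and applications.
\newblock {\em Adv. Math.}, 229(1):1--25, 2012.

\bibitem[Kro16]{Kro16}
R.~Krone.
\newblock Equivariant {G}r\"obner bases of symmetric toric ideals.
\newblock arXiv:1604.08517, 2016.

\bibitem[LT17]{LT17}
R.~Lazi\'c and P.~Totzke.
\newblock What makes {P}etri nets harder to verify: stack or data?
\newblock In {\em Concurrency, Security, and Puzzles}, volume 10160 of {\em Lecture Notes in Comput. Sci.}, pages 144--161. Springer, 2017.

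\bibitem[MM82]{MM82}
E.~W. Mayr and A.~R. Meyer.
\newblock The complexity of the word problems for commutative semigroups and polynomial ideals.
\newblock {\em Adv. Math.}, 46:305--329, 1982.

\bibitem[Pro07]{Pro07}
C.~Procesi.
\newblock {\em Lie Groups: An Approach through Invariants and Representations}.
\newblock Springer, 2007.

\bibitem[Sno13]{Sno13}
A.~Snowden.
\newblock Syzygies of {S}egre embeddings and {$\Delta$}-modules.
\newblock {\em Duke Math. J.}, 162(2):225--277, 2013.

\end{thebibliography}
\end{document}
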